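\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qu}[thm]{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{nt}[thm]{Notation}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\lcm}{lcm}
\newcommand{\Cr}{\mathcal C}
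\newcommand{\Pp}{\mathcal P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\tens}{\otimes}
\newcommand{\tB}{\widetilde B}
\newcommand{\tb}{\tilde b}
\newcommand{\bT}{\overline T}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}
\title[Division algebras and categorification]{Division algebras and the categorification of skew-symmetrizable cluster algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We categorify skew-symmetrizable cluster algebras by means of noncommutative division algebras over iterated Laurent series fields. The cluster monomials are recovered by a cluster character built from motivic Serre invariants. The construction applies to every cluster algebra of rank at most $5$, and to every cluster algebra having a skew-symmetrizer made of squares. In the other direction, we give a matrix of size $10$ whose exchange relations do not lift to triangles between rigid objects in any Krull-Schmidt triangulated category. As a consequence, the matrices having a skew-symmetrizer with entries in a given set $S$ can all be categorified if and only if the product of any two elements of $S$ is a square.
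\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Cluster algebras}
A cluster algebra of rank $n$, in the sense of Fomin and Zelevinsky \cite{FZ02}, is governed by an integer $n\times n$ matrix $B$. We suppose throughout that $B$ is skew-symmetrizable: there are positive integers $(d_i)$, called a skew-symmetrizer, such that $d_ib_{ij}=-d_jb_{ji}$. Each vertex $t$ of the $n$-regular tree carries a matrix $B_t$ and cluster variables $x_{1;t},\dots,x_{n;t}$, and $B=B_{t_0}$. Along an edge labelled $k$ the matrix is mutated and, up to coefficients, $x_k$ is exchanged according to
\[
x_kx_k'=\prod_i x_i^{[-b_{ik}]_+}+\prod_i x_i^{[b_{ik}]_+},\qquad [b]_+=\max(b,0).
\]

An additive categorification replaces cluster variables by rigid objects and the two monomials by the middle terms of two triangles. A cluster character then leads back from objects to variables \cite{BMRRT06,CC06,Pa08}. Every skew-symmetric matrix has such a categorification, by the works of Derksen, Weyman, Zelevinsky \cite{DWZ08,DWZ10}, Amiot \cite{Am09}, Keller, Yang \cite{KY11} and Plamondon \cite{Pl11}.

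Demonet \cite{De11} went beyond the skew-symmetric case by letting a finite group act on a stably $2$-Calabi-Yau category. He proved that mutation of orbits agrees with matrix mutation, obtained a cluster character, and categorified the acyclic cluster algebras. His application to the linear independence of cluster monomials has since been extended to all skew-symmetrizable matrices in \cite{GHKK18}. The scope of the categorification itself has remained unclear.

\begin{qu}\label{question}
Can every skew-symmetrizable cluster algebra be categorified?
\end{qu}

For species with potential, this is asked in \cite[question 2.23]{GL17}. Non-degenerate potentials are known when $B$ is the product of a diagonal and a skew-symmetric integer matrix \cite{De10} (see also \cite{Lo17}), when the $d_i$ are pairwise coprime \cite{LZ16}, and for families of orbifolds \cite{GL17}. Other models of acyclic algebras are given in \cite{Ru15,GLS17}, and mutation of species over perfect fields is studied in \cite{So25}. The closest work to ours is the recent paper of Fei \cite{Fe26}. For species of fields over $\C(\!(z)\!)$, he shows that a non-degenerate potential exists exactly when the species is \emph{good}, and he obtains cluster characters and bases from traces of monodromy. This covers all matrices built from one vertex by mutations and triangular extensions.

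Several of these frameworks are known to miss some matrices. There are counterexamples for group species \cite{De10}, for unfoldings \cite[\S 14]{LZ16} and for cyclic field extensions \cite{GL17}, and \cite{Fe26} reports a failure of goodness on four vertices. Each of them concerns one particular construction. In this article we enlarge the class of categorified matrices, and we give an obstruction which does not depend on the construction.

\subsection{Species over division algebras}
The difficulty appears on a path with three vertices. Put a field $K$ on the middle vertex and a division $K$-algebra $D$ of dimension $4$ on the two others. Mutation at the middle vertex creates the bimodule $D\tens_KD$. If $D$ is a Galois extension, this is a sum of four different simple bimodules, and it cannot be cancelled against $D^4$, although the exchange matrix does not distinguish the two. If $D$ is a quaternion algebra, then $D\tens_KD\simeq D^4$ and the difficulty disappears.

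The cluster character then needs a new ingredient. The variety of $D$-lines in $D^2$ is a form of $\Gr(2,4)$. Its Euler characteristic is $6$, whereas the exchange relation requires $2$. Galois traces do not help, as this is an inner form. We work over the fields
\[
K_\nu=\C(\!(z_1)\!)\cdots(\!(z_\nu)\!),
\]
which have many noncommutative division algebras when $\nu\geq2$. By iterating the motivic Serre invariant \cite{LS03,Ni11}, we obtain an Euler characteristic $\chi$ of $K_\nu$-varieties which vanishes on varieties without rational points. It gives the value $2$ above.

\subsection{Categorification of skew-symmetrizable cluster algebras}
We call \emph{model} of $B$ a family of objects $T_{i;t}$ of a triangulated category, such that each $T_t=\bigoplus_iT_{i;t}$ is rigid and each exchange relation is lifted by two triangles (definition \ref{model}). We assume no base field, no finiteness of morphism spaces and no Calabi-Yau property. We allow loops and decomposable $T_{i;t}$, so that the categorifications of \cite{De11} give models. A model over a field is \emph{strict} if the $T_{i;t}$ are indecomposable and without loops, with finite dimensional residue division algebras. We prove (see theorem \ref{main} and corollary \ref{cases}):

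\begin{thmA}
Suppose that $B$ has a skew-symmetrizer $(d_i)$ with the following property:
\begin{itemize}
\item[$(*)$] for each prime $p$ and each $i$ such that the valuation $v_p(d_i)$ is odd, there is at most one $j$ such that $p$ does not divide $b_{ij}b_{ji}$.
\end{itemize}
Then $B$ has a strict model over some $K_\nu$. This applies to every matrix of size at most $5$, and to every matrix having a skew-symmetrizer made of squares.
\end{thmA}

The same construction applies to the matrices obtained in \cite{De11} from abelian groups, hence to acyclic matrices, and to the good species of \cite{Fe26}. A strict model determines the cluster algebra (see theorem \ref{character}):

\begin{thmB}
In a strict model over $K_\nu$, the rule $T_{i;t}\mapsto x_{i;t}$ is a bijection from the isomorphism classes of the $T_{i;t}$ to the cluster variables with principal coefficients. If $X=\bigoplus_iT_{i;t}^{a_i}$, then the $\mathbf g$-vector of $\prod_ix_{i;t}^{a_i}$ is the index of $X$, and its $F$-polynomial is
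\[
\sum_e\chi\bigl(\Gr_e\Hom(T_{t_0},X[1])\bigr)\,y^e.
\]
\end{thmB}

\subsection{Applications}
For positive integers $r$ and $s$, we define in section \ref{nogo} a matrix $B(r,s)$ of size $2rs+6$, whose skew-symmetrizer takes the values $r$ and $s$. We then show (see theorem \ref{obstruction}):

\begin{thmC}
The matrix $B(r,s)$ has a model if and only if $rs$ is a square. If $r\neq s$, it has no categorification in the sense of \cite{De11}, and no strict model with commutative residue algebras.
\end{thmC}

Thus $B(1,2)$, of size $10$, answers question \ref{question} negatively. On the other hand, $B(1,4)$ is categorified by theorems A and B, but not by a group action as in \cite{De11} or by a good species of fields. The positive and negative results meet in the following statement (see corollary \ref{dichotomy}):

\begin{thmD}
For a set $S$ of positive integers, the following are equivalent:
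\begin{enumerate}
\item every matrix having a skew-symmetrizer with entries in $S$ has a model;
\item every such matrix has a strict model over some $K_\nu$;
\item the product of any two elements of $S$ is a square.
\end{enumerate}
\end{thmD}

Let us state the limits of these results. As in \cite{Pl11}, our categories need not be $\Hom$-finite. Coefficients are recovered from $F$-polynomials and not from projective objects. We do not decide whether all matrices of size $6$ to $9$ have a model. Finally, theorem C says nothing about monoidal categorifications.

\section{Species and Euler characteristics}

\subsection{Definitions and first properties}\label{species}
Let $K$ be a field of characteristic $0$. In this section, algebras and bimodules are finite dimensional over $K$, which acts centrally. Let $D_1,\dots,D_n$ be division algebras. Put $d_i=\dim_KD_i$ and let $m_i$ be the degree of $D_i$ over its centre. Choose a finite Galois extension $E/K$, with group $G$, such that
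\[
D_i\tens_KE=\prod_{u\in I_i}\End_E(L_u),\qquad \dim_EL_u=m_i.
\]
The group $G$ acts transitively on each $I_i$, and $d_i=|I_i|m_i^2$. Put $I=\coprod_iI_i$. A $(D_j,D_i)$-bimodule $A$ decomposes as
\[
A\tens_KE=\bigoplus_{u\in I_i,\ v\in I_j}\Hom_E(L_u,L_v)\tens_EA_{uv}.
\]
We call $s(A)=(\dim_EA_{uv})$ its \emph{split matrix}. It is $G$-invariant, and $s(A'\tens_{D_j}A)=s(A)s(A')$. The simple $(D_j,D_i)$-bimodules correspond to the simple factors of $D_j\tens_KD_i^{\mathrm{op}}$, hence to the $G$-orbits in $I_i\times I_j$. The split matrix of a simple bimodule is a positive multiple of the indicator function of its orbit.

\begin{df}
A \emph{species} consists of the $D_i$ and of $(D_j,D_i)$-bimodules $A_{ij}$ such that $A_{ij}=0$ or $A_{ji}=0$ for all $i,j$. Its \emph{exchange matrix} $B$ is given by $d_ib_{ij}=\dim_KA_{ij}-\dim_KA_{ji}$. Its \emph{split matrix} is the skew-symmetric $I\times I$ matrix $\tB=(\tb_{uv})$ with blocks $\tB_{ij}=s(A_{ij})-{}^{\mathrm t}s(A_{ji})$.
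\end{df}

Counting dimensions gives, for $u\in I_i$,
\begin{equation}\label{fold}
b_{ij}=\frac{m_j}{m_i}\sum_{v\in I_j}\tb_{uv}.
\end{equation}

Call a skew-symmetric $I\times I$ matrix \emph{coherent} if each block is nonnegative or nonpositive. Its diagonal blocks then vanish, so the mutations at the vertices of $I_k$ commute. Their product $\tilde\mu_k$ changes the sign of $\tB_{ik}$ and $\tB_{ki}$. For $i,j\neq k$, it adds $\varepsilon\tB_{ik}\tB_{kj}$ to $\tB_{ij}$ if $\tB_{ik}$ and $\tB_{kj}$ have the same sign $\varepsilon$, and otherwise leaves $\tB_{ij}$ unchanged.

\begin{df}
A species is \emph{stable} if its split matrix remains coherent after every sequence of operations $\tilde\mu_k$.
\end{df}

This is the condition of \cite{De11} that no $\Gamma$-loops or $\Gamma$-$2$-cycles appear. Over $K_1$ all the $D_i$ are fields, and it is the goodness condition of \cite{Fe26}.

\begin{lem}\label{folding}
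For a stable species, \eqref{fold} still holds after applying a sequence of mutations $\mu_k$ to $B$ and the corresponding sequence of $\tilde\mu_k$ to $\tB$.
\end{lem}

\begin{proof}
By induction, $\tB_{ij}$ has the sign of $b_{ij}$ and constant row sums $b_{ij}m_i/m_j$. Hence the row sums of $\tB_{ik}\tB_{kj}$ are $b_{ik}b_{kj}m_i/m_j$, which gives the mutation rule for $B$.
\end{proof}

\begin{ex}\label{abelian}
Let $\Gamma=\prod_{a=1}^c\Z/n_a\Z$ act on a skew-symmetric matrix $\tB$, with orbits $I_i$ and stabilizers $\Gamma_i$. Suppose that $\tB$ remains coherent under all orbit mutations. Over $K=K_{2c}$, the tensor product $\Delta$ of the symbol algebras $(z_{2a-1},z_{2a})_{n_a}$ is a central division algebra. It has a maximal subfield $E$ which is Galois with group $\Gamma$. The simple bimodules over the fields $F_i=E^{\Gamma_i}$ have indicator functions as split matrices, so $\tB$ is the split matrix of a species on the $F_i$.

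Tensor this species with $\Delta$, and replace $F_i\tens\Delta$ by the Morita equivalent centralizer $D_i$ of $F_i$ in $\Delta$. This gives a stable species with split matrix $\tB$ and $m_i=|\Gamma_i|$. By \eqref{fold}, $b_{ij}=\sum_{u\in I_i}\tb_{uv}$ for $v\in I_j$, which is the folded matrix of \cite{De11}. By \cite[theorem C]{De11} and its proof, every acyclic matrix arises in this way.
\end{ex}

\subsection{An Euler characteristic for rational points}
A variety is a reduced separated scheme of finite type. We use the following theorem of Nicaise.

\begin{thm}[{\cite[theorem 5.4]{Ni11}}]
Let $k$ be a field of characteristic $0$. There is a ring morphism $S:K_0(\mathrm{Var}_{k(\!(z)\!)})\to K_0(\mathrm{Var}_k)/([\mathbb A^1]-1)$ which sends a smooth proper variety to the class of the special fibre of any of its weak N\'eron models.
\end{thm}

\begin{prop}\label{chi}
For each $\nu\geq0$, there is a ring morphism $\chi:K_0(\mathrm{Var}_{K_\nu})\to\Z$ such that $\chi(\mathbb A^1)=1$, and $\chi(Z)=0$ whenever $Z(K_\nu)=\emptyset$.
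\end{prop}

\begin{proof}
For $\nu=0$, take the Euler characteristic with compact support. For $\nu>0$, compose $S$ with the morphism obtained for $K_{\nu-1}$. Then $\chi(\mathbb P^1)=2$, so $\chi(\mathbb A^1)=1$.

Suppose that $Z(K_\nu)=\emptyset$, and argue by induction on $\dim Z$. By stratifying, we may take $Z$ smooth and connected. Let $\overline Z$ be a smooth compactification. If it had a rational point, its rational points would be Zariski dense by the implicit function theorem, and one would lie in $Z$. So it has none, and $\chi(\overline Z\setminus Z)=0$ by induction. A weak N\'eron model of $\overline Z$ is smooth, so by Hensel's lemma its special fibre has no $K_{\nu-1}$-point. Hence $\chi(\overline Z)=0$.
\end{proof}

\begin{lem}\label{binomial}
Let $D$ be a division algebra of dimension $d$ over $K=K_\nu$. Let $\mathcal Q$ be a vector bundle of rank $dm$ on a variety $Z$, with a right action of $D$. Let $\Gr_j(\mathcal Q)$ be the variety of $D$-stable subspaces of dimension $dj$ in the fibres of $\mathcal Q$. Then $\chi(\Gr_j(\mathcal Q))=\binom mj\chi(Z)$.
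\end{lem}

\begin{proof}
Suppose first that $Z=\operatorname{Spec}K$, so that $\mathcal Q\simeq D^m$. Reduced echelon forms over $D$ define $\binom mj$ disjoint locally closed subvarieties of $\Gr_j(D^m)$. Each is an affine space, and together they contain all rational points. Proposition \ref{chi} gives the result.

In general, use noetherian induction on $Z$. If $Z(K)=\emptyset$, both sides vanish. Otherwise, lift a $D$-basis of the fibre at a rational point to local sections. They identify $\mathcal Q$ with $\mathcal O\tens_KD^m$ on a non-empty open set $Z_0$, over which $\Gr_j(\mathcal Q)$ is $Z_0\times\Gr_j(D^m)$. Apply the induction hypothesis to $Z\setminus Z_0$.
\end{proof}

\section{Categorification of skew-symmetrizable cluster algebras}

\subsection{Mutation of rigid objects}
The following definition retains only the exchange triangles from the cluster structures of \cite{BIRS09}.

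\begin{df}\label{model}
A \emph{model} of $B$ in a triangulated category $\Cr$ is a family of non-zero objects $T_{i;t}$, each a finite direct sum of objects with local endomorphism rings, such that:
\begin{enumerate}
\item the object $T_t=\bigoplus_iT_{i;t}$ is rigid, that is $\Hom(T_t,T_t[1])=0$, and $T_{i;t}$, $T_{j;t}$ have no common indecomposable summand for $i\neq j$;
\item if $t$ and $t'$ are joined by an edge labelled $k$, then $T_{i;t'}=T_{i;t}$ for $i\neq k$, and there is a triangle
\[
T_{k;t}\to\bigoplus_iT_{i;t}^{[-b^t_{ik}]_+}\to T_{k;t'}\to T_{k;t}[1].
\]
\end{enumerate}
\end{df}

\begin{nt}\label{notation}
We denote by $\langle Y\rangle$ the ideal of morphisms factoring through $\add Y$. Put
\[
H_i^t=\End(T_{i;t})\Big/\Bigl\langle\bigoplus_{l\neq i}T_{l;t}\Bigr\rangle,\qquad
A^t_{ij}=\Hom(T_{i;t},T_{j;t})\Big/\Bigl\langle\bigoplus_{l\neq i,j}T_{l;t}\Bigr\rangle\quad(i\neq j).
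\]
The first ideal lies in the radical, so $H^t_i$ is a non-zero semilocal ring. When an edge from $t$ to $t'$ with label $k$ is fixed, we write $b_{ij}=b_{ij}^t$, $T_i=T_{i;t}$, $T_k^*=T_{k;t'}$ and $\bT=\bigoplus_{i\neq k}T_i$. Axiom (2), applied in both directions, gives triangles
\begin{equation}\label{triangles}
T_k\xrightarrow{\iota}U\xrightarrow{\pi'}T_k^*\to T_k[1],\qquad
T_k^*\xrightarrow{\iota'}V\xrightarrow{\pi}T_k\to T_k^*[1],
\end{equation}
where $U=\bigoplus_iT_i^{[-b_{ik}]_+}$ and $V=\bigoplus_iT_i^{[b_{ik}]_+}$.
\end{nt}

\begin{df}
Let $\Cr$ be linear over a field $K$. A model is \emph{strict} if each $H^t_i$ is a finite dimensional division $K$-algebra. We call these its \emph{residue algebras}.
\end{df}

In a strict model, each $\End(T_{i;t})$ is local, and its radical consists of the maps which factor through the other summands of $T_t$.

\begin{ex}\label{group}
Let a finite group $\Gamma$ act on a Frobenius category so as to categorify, in the sense of \cite{De11}, a matrix with principal part $B$. Choose an indecomposable $X_i$ in each non-projective orbit of summands of a $\Gamma$-stable cluster-tilting object, and put $T_i=\bigoplus_{g\in\Gamma}g\tens X_i$. Summing the translates of the exchange sequences of \cite[\S\S 3.3--3.4]{De11} gives a model of $B$ in the stable category. The number $o_i$ of simple factors of $H_i$ modulo its radical is the size of the orbit of $X_i$, and $b_{ij}o_j=-b_{ji}o_i$.
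\end{ex}

\begin{lem}\label{basic}
With notation \ref{notation}, the following hold.
\begin{enumerate}
\item The maps $\iota,\iota'$ are minimal left $\add\bT$-approximations, and $\pi,\pi'$ are minimal right $\add\bT$-approximations.
\item For $i\neq k$, one has $H_i^t=\End(T_i)/\langle\bigoplus_{l\neq i,k}T_l\rangle=H_i^{t'}$.
\item The group $\Hom(T_k^*,T_k[1])$ is free of rank one over $H_k^t$ and over $H_k^{t'}$, and $H_k^t\simeq H_k^{t'}$.
\item For $i\neq k$, the $(H_k^t,H_i^t)$-bimodule $A^t_{ik}$ is free of rank $[b_{ik}]_+$ on the right and free of rank $[-b_{ki}]_+$ on the left.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Rigidity of $T_t$ and $T_{t'}$ shows that these maps are approximations. They are minimal because all four lie in the radical.

(2) One of $U$ and $V$ has no summand $T_i$. By (1), a composite $T_i\to T_k\to T_i$ factors through both of them, and so does a composite $T_i\to T_k^*\to T_i$.

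(3) Let $\delta:T_k^*\to T_k[1]$ be the connecting map. Since $\Hom(U,T_k[1])=0$, the map $f\mapsto f[1]\delta$ from $\End(T_k)$ to $\Hom(T_k^*,T_k[1])$ is surjective. Its kernel consists of the maps factoring through $\iota$, so it is $\langle\bT\rangle$. The same argument applies to $f'\mapsto\delta f'$. The rule $f[1]\delta=\delta f'$ then defines a ring isomorphism.

(4) Let $J=\langle\bigoplus_{l\neq i,k}T_l\rangle$. By (1) and (2), $\pi$ induces a surjection from $\Hom(T_i,V)/J=(H_i^t)^{[b_{ik}]_+}$ to $A^t_{ik}$. Suppose that $b_{ik}>0$ and that $f:T_i\to V$ satisfies $\pi f\in J$. As $\pi$ is an approximation, $\pi f=\pi f_1$ with $f_1\in J$. Then $f-f_1$ factors through $T_k^*$, hence through $U$. But $U$ has no summand $T_i$, so $f\in J$. The statement on the left is dual, using the mutation at $i$.
\end{proof}

Note that (2) and (3) use only rigidity and the triangles \eqref{triangles}. In a strict model, (2) and (3) show that $d_i=\dim_KH_i^t$ does not depend on $t$. By (4), $(d_i)$ is a skew-symmetrizer of every $B_t$.

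\subsection{Descent of cluster categories}
For a dg algebra $\Pi$, let $\Cr(\Pi)$ be the Verdier quotient of $\per\Pi$ by the perfect modules of finite dimensional total homology. We need two results on the skew-symmetric case.

\begin{thm}[{\cite[corollary 7.4]{DWZ08}}]\label{generic}
Let $Q$ be a quiver without loops or $2$-cycles. There are countably many non-zero polynomials, each in finitely many coefficients of a potential on $Q$, such that a potential at which none of them vanishes is non-degenerate.
\end{thm}

\begin{thm}[\cite{KY11}, \cite{Pl11}]\label{KY}
Let $\Pi$ be the complete Ginzburg dg algebra of a non-degenerate quiver with potential $(Q,W)$ over a field $E$. Then the objects $e_u\Pi$ of $\Cr(\Pi)$ are the initial objects of a strict model of the matrix of $Q$, with residue algebras $E$. Moreover $\End_{\Cr(\Pi)}(\Pi)=H^0\Pi$.
\end{thm}

Indeed, \cite[theorem 3.2 and \S 4]{KY11} give the two triangles and identify the cluster categories of $(Q,W)$ and of its mutations. Rigidity and the computation of endomorphisms are \cite[lemma 2.9]{Pl11}. That lemma is stated for an algebraically closed field, but its proof uses only truncations and the $3$-Calabi-Yau property of $\Pi$, which hold over any field \cite[appendix]{KY11}.

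\begin{lem}\label{descent}
Let $E/K$ be a finite extension of infinite fields. Let $X\mapsto X_E$ be a $K$-linear functor from a $K$-linear category to an $E$-linear one, such that $\Hom(X_E,Y_E)=\Hom(X,Y)\tens_KE$. Suppose that $\Lambda=\End(Y_E)$ is finite dimensional modulo its radical $J$, and that $\Hom(X_E,Y_E)=\Lambda f$. Then there is $f_0:X\to Y$ such that $(f_0)_E=gf$ with $g$ invertible in $\Lambda$.
\end{lem}

\begin{proof}
The space $\Lambda f/Jf$ is a linear quotient of $\Lambda/J$. The image of the units is a non-empty Zariski open subset of it. The image of $\Hom(X,Y)$ is a $K$-subspace which spans it over $E$, so it is Zariski dense. Hence some $f_0$ satisfies $(f_0)_E=gf+jf$ with $g$ a unit and $j\in J$, and $g+j$ is a unit.
\end{proof}

For species of fields over $K_1$, the existence of the potential in the next proof is due to Fei \cite[theorem A]{Fe26}. Genericity arguments of this kind go back to \cite{DWZ08,LZ16}.

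\begin{thm}\label{existence}
Let $K$ be an uncountable field of characteristic $0$. The exchange matrix $B$ of a stable species over $K$ has a strict model over $K$, with residue algebras $D_i$.
\end{thm}

\begin{proof}
We keep the notation of section \ref{species} and proceed in three steps.

\emph{The potential.} Let $Q$ be the quiver with vertex set $I$ whose space of arrows from $u\in I_i$ to $v\in I_j$ is $(A_{ij})_{uv}$. Its matrix is $\tB$. Let $\sigma\in G$. By the Skolem-Noether theorem, the action of $\sigma$ on the $D_i\tens E$ is induced by $\sigma$-semilinear bijections $\varphi_u:L_u\to L_{\sigma u}$, unique up to scalars. Its action on the $A_{ij}\tens E$ then has the form
\begin{equation}\label{action}
h\tens a\longmapsto\varphi_vh\varphi_u^{-1}\tens\bar\sigma(a),
\end{equation}
where $\bar\sigma$ is a semilinear automorphism of the space of arrows. We extend $\bar\sigma$ multiplicatively to paths.

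Multiplying each $\varphi_u$ by $\lambda_u$ multiplies $\bar\sigma$ by $\lambda_u/\lambda_v$ on the paths from $u$ to $v$. This has no effect on cycles. Hence $G$ acts semilinearly on the space of potentials of each degree, taken up to cyclic equivalence, and this space has a basis of invariant vectors. Write the polynomials of theorem \ref{generic} in these bases. Their coefficients generate a countable subfield of $E$. Choose coordinates in $K$ which are algebraically independent over this subfield. We obtain a $G$-invariant non-degenerate potential $W$.

\emph{The category.} Let $\Pi$ be the complete Ginzburg dg algebra of $(Q,W)$ over $E$. Extend $\bar\sigma$ to $\Pi$, contragrediently on the arrows of degree $-1$ and by permuting the loops of degree $-2$. It commutes with the differential, because $W$ is invariant and the element $\sum_a[a,a^*]$ does not depend on the basis of arrows. The dg algebra
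\[
\Pi'=\bigoplus_{u,v}\Hom_E(L_u,L_v)\tens_Ee_v\Pi e_u
\]
is Morita equivalent to $\Pi$. On $\Pi'$, formula \eqref{action} is independent of the choice of the $\varphi_u$, so it defines a semilinear action of $G$. By Galois descent, the invariants form a dg $K$-algebra $\Pi_K$ which contains $\prod_iD_i$ and satisfies $\Pi_K\tens_KE=\Pi'$.

Put $\Cr=\Cr(\Pi_K)$. Extension and restriction of scalars are adjoint, and they preserve both perfect modules and finite dimensional homology. So they induce adjoint functors between $\Cr$ and $\Cr(\Pi')\simeq\Cr(\Pi)$. As the restriction of $Y_E$ is $Y\tens_KE$, we get $\Hom(X_E,Y_E)=\Hom(X,Y)\tens_KE$.

\emph{The objects.} Let $(\widetilde T_{u;\tilde t})$ be the model of $\tB$ given by theorem \ref{KY}. To each $t$, associate the vertex $\tilde t$ reached by the corresponding sequence of $\tilde\mu_k$. We construct the $T_{i;t}$ by induction on the distance from $t_0$, in such a way that
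\begin{equation}\label{induction}
(T_{i;t})_E\simeq\bigoplus_{u\in I_i}\widetilde T_{u;\tilde t}^{\,m_i}\qquad\text{and}\qquad H_i^t\simeq D_i.
\end{equation}
These conditions imply that $T_t$ is rigid and that its $n$ summands are not isomorphic. They also imply that $\End(T_{i;t})$ is local. Indeed, the ideal defining $H_i^t$ lies in the radical after extension of scalars, hence also before.

Let $T_{i;t_0}=1_i\Pi_K$, where $1_i$ is the unit of $D_i$. The first condition is clear. As $Q$ has no arrow inside $I_i$, the map $D_i\to H_i^{t_0}$ becomes bijective over $E$, so it is bijective.

Suppose \eqref{induction} holds at $t$, and let $t'$ be the next vertex along an edge labelled $k$. By stability there is no arrow inside $I_k$ at $\tilde t$. So the middle terms of the exchange triangles at the vertices $u\in I_k$ involve only vertices outside $I_k$. Add $m_k$ copies of the first triangle for each $u\in I_k$. For $v\in I_i$, the multiplicity of $\widetilde T_v$ in the middle term is
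\[
m_k\sum_{u\in I_k}[-\tb_{vu}]_+=m_i[-b_{ik}]_+,
\]
by coherence and lemma \ref{folding}. So we get a triangle
\[
(T_k)_E\xrightarrow{f}U_E\to\bigoplus_{u\in I_k}\widetilde T_{u;\tilde t'}^{\,m_k}\to(T_k)_E[1],
\]
where $U$ is as in \eqref{triangles} and $f$ is a left $\add\bT_E$-approximation. Lemma \ref{descent} gives $f_0:T_k\to U$ such that $(f_0)_E$ is isomorphic to $f$. Let $T_k^*$ be the cone of $f_0$. It satisfies the first condition of \eqref{induction}.

In the same way, the second triangles give a map $T_k^*\to V$ whose cone $Y$ satisfies $Y_E\simeq(T_k)_E$. By lemma \ref{descent}, some map $Y\to T_k$ becomes invertible over $E$. Its cone has zero endomorphism ring, so $Y\simeq T_k$. We now have both triangles \eqref{triangles}. The second condition of \eqref{induction} at $t'$ follows from parts (2) and (3) of lemma \ref{basic}.
\end{proof}

\subsection{Cluster characters}
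In this section, we fix a strict model of $B$ over $K=K_\nu$, with $d_i=\dim_KH_i^t$. For an object $X$, write $M(Y)=\Hom(Y,X[1])$.

\begin{df}
An object $X$ is \emph{finite at $t$} if $M(T_t)$ is finite dimensional and there is a triangle $T^1\to T^0\to X\to T^1[1]$ with $T^0,T^1\in\add T_t$. Its \emph{index} is $\ind_tX=[T^0]-[T^1]\in\Z^n$. Its \emph{$F$-polynomial} is
\[
F^t_X=\sum_{e\in\mathbb N^n}\chi(\Gr_eM(T_t))\,y^e,
\]
where $\Gr_eM(T_t)$ is the projective $K$-variety of $\End(T_t)$-submodules $N=\bigoplus_iN_i$ with $N_i\subset M(T_{i;t})$ of dimension $d_ie_i$.
\end{df}

The index is well defined, by Schanuel's lemma and rigidity. The zero submodule and the whole module each contribute a monomial with coefficient $1$.

Fix an edge as in notation \ref{notation}, and let $X$ be finite at $t$. After removing trivial summands, we can assume that $f:T^1\to T^0$ lies in the radical. Write
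\[
T^0=T_k^{h'}\oplus\bT^0,\qquad T^1=T_k^{h}\oplus\bT^1,\qquad\bT^0,\bT^1\in\add\bT.
\]
The triangles \eqref{triangles} give exact sequences
\[
M(T_k^*)\xrightarrow{\beta'}M(U)\xrightarrow{\alpha}M(T_k),\qquad
M(T_k)\xrightarrow{\beta}M(V)\xrightarrow{\alpha'}M(T_k^*).
\]
The next lemma adapts arguments of \cite{DK08} and \cite[proposition 2.7]{Pl11}.

\begin{lem}\label{index}
One has $\dim\ker\beta=d_kh$ and $\dim\ker\beta'=d_kh'$. The object $X$ is finite at $t'$. If $g=\ind_tX$ and $g'=\ind_{t'}X$, then
\[
g_k=h'-h,\qquad g'_k=-g_k,\qquad g'_j=g_j+[b_{jk}]_+g_k+b_{jk}h\quad(j\neq k).
\]
\end{lem}

\begin{proof}
Let $Y=V^{h'}\oplus\bT^0$, and let $Y\to T^0$ be induced by $\pi$. As $f$ is radical and the model is strict, $f$ factors through $Y$. The octahedral axiom for $Y\to T^0\to X$ gives triangles
\[
P\to Y\to X\to P[1]\qquad\text{and}\qquad(T_k^*)^{h'}\to P\to T^1\to(T_k^*)^{h'}[1].
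\]
The last map is the composite of $f$ with $T^0\to(T_k^*)^{h'}[1]$, so it vanishes. Hence $P\simeq(T_k^*)^{h'}\oplus T_k^h\oplus\bT^1$. Since $\Hom(\bT,P[1])=0$, the map $Y\to X$ is a right $\add\bT$-approximation.

By the second triangle of \eqref{triangles}, $\ker\beta$ is the cokernel of $\Hom(V,X)\to\Hom(T_k^*,X)$, which is $\Hom(T_k^*,X)/\langle\bT\rangle$. This is also the cokernel of $\Hom(T_k^*,Y)\to\Hom(T_k^*,X)$. As $\Hom(T_k^*,Y[1])=0$, we obtain
\[
\ker\beta\simeq\Hom(T_k^*,P[1])\simeq\Hom(T_k^*,T_k[1])^h.
\]
This has dimension $d_kh$ by lemma \ref{basic}. Symmetrically, $\ker\beta'\simeq\Hom(T_k,T_k^*[1])^{h'}$. In particular $M(T_k^*)$ is finite dimensional.

Now form the homotopy pushout $Y'$ of $P\to Y$ along the map $P\to(T_k^*)^{h'}\oplus U^h\oplus\bT^1$ induced by $\iota$. It is an extension of $(T_k^*)^h$ by $Y$, which splits by rigidity. We get a triangle
\[
(T_k^*)^{h'}\oplus U^h\oplus\bT^1\to V^{h'}\oplus\bT^0\oplus(T_k^*)^h\to X\to.
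\]
Thus $X$ is finite at $t'$, with $g'_k=h-h'$ and $g'_j=g_j+h'[b_{jk}]_+-h[-b_{jk}]_+$.
\end{proof}

The following proof uses the fibration of \cite[lemma 5.2]{DWZ10}. For ramified species over $K_1$, the corresponding formula with monodromy traces is \cite[theorem C]{Fe26}.

\begin{prop}\label{Fmutation}
Put $y_k'=y_k^{-1}$ and $y_i'=y_iy_k^{[b_{ki}]_+}(1+y_k)^{-b_{ki}}$ for $i\neq k$. Then
\[
(1+y_k)^{-h}F_X^t(y)=(1+y_k')^{-h'}F_X^{t'}(y').
\]
\end{prop}

\begin{proof}
Fix $(e_i)_{i\neq k}$, and let $Z$ be the variety of $\End(\bT)$-submodules $N$ of $M(\bT)$ with $\dim N_i=d_ie_i$. Such an $N$ defines subspaces $N(U)\subset M(U)$ and $N(V)\subset M(V)$. Since $(d_i)$ is a skew-symmetrizer, their dimensions are $d_kn_U$ and $d_kn_V$, where
\[
n_U=\sum_i[b_{ki}]_+e_i,\qquad n_V=\sum_i[-b_{ki}]_+e_i.
\]

As $\iota$ and $\pi$ are approximations, $\alpha N(U)$ is spanned by the images of $N$ under all maps $T_k\to\bT$. Likewise, $\beta^{-1}N(V)$ consists of the vectors sent into $N$ by all maps $\bT\to T_k$. Hence both are $\End(T_k)$-stable, the first is contained in the second, and $\langle\bT\rangle$ sends the second into the first. So $\beta^{-1}N(V)/\alpha N(U)$ carries an action of $H_k^t$. Its stable subspaces correspond to the submodules of $M(T_t)$ which restrict to $N$. This holds over every extension of $K$. The same description applies at $t'$, with the quotient $\beta'^{-1}N(U)/\alpha'N(V)$.

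Stratify $Z$ by the dimensions of $\alpha N(U)$ and $\alpha'N(V)$. On a stratum $Z_0$, both quotients are vector bundles. If $Z_0(K)=\emptyset$, the parts of the Grassmannians lying over $Z_0$ have no rational point and contribute $0$. Otherwise, the two dimensions have the form $d_k\rho$ and $d_k\rho'$ with $\rho,\rho'$ integers, because a finite dimensional module over $\End(T_k)$ or $\End(T_k^*)$ has dimension divisible by $d_k$. From $\im\beta=\ker\alpha'$, $\im\beta'=\ker\alpha$ and lemma \ref{index}, we get
\[
\dim\beta^{-1}N(V)=d_k(h+n_V-\rho'),\qquad\dim\beta'^{-1}N(U)=d_k(h'+n_U-\rho).
\]
By lemma \ref{binomial}, the contributions of $Z_0$ to the two sides of the desired identity are $\chi(Z_0)$ times
\[
y_k^{\rho}(1+y_k)^{n_V-\rho-\rho'}\prod_{i\neq k}y_i^{e_i}\qquad\text{and}\qquad
(y_k')^{\rho'}(1+y_k')^{n_U-\rho-\rho'}\prod_{i\neq k}(y_i')^{e_i}.
\]
They are equal, since $\prod_{i\neq k}(y_i')^{e_i}=y_k^{n_U}(1+y_k)^{n_V-n_U}\prod_{i\neq k}y_i^{e_i}$.
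\end{proof}

We compare these rules with those of Fomin and Zelevinsky.

\begin{prop}[{\cite[propositions 5.2 and 6.8]{FZ07}; see \cite[proposition 2.4]{DWZ10}}]\label{FZ}
Let $(g,F)$ and $(g',F')$ be the $\mathbf g$-vector and $F$-polynomial of a cluster variable with respect to $t$ and to $t'$. These polynomials are not divisible by any variable. There are integers $h_k,h_k'$ such that $g_k=h_k-h_k'$, $g_k'=-g_k$,
\[
g_j'=g_j+[b_{jk}]_+g_k-b_{jk}h_k\quad(j\neq k),\qquad(1+y_k)^{h_k}F(y)=(1+y_k')^{h_k'}F'(y').
\]
\end{prop}

By taking sums and products, the same holds for cluster monomials.

\begin{thm}\label{character}
Let $X=\bigoplus_lT_{l;s}^{a_l}$ for some vertex $s$. Then $X$ is finite at every $t$, and $\ind_tX$ and $F_X^t$ are the $\mathbf g$-vector and the $F$-polynomial of $\prod_lx_{l;s}^{a_l}$ with respect to $t$. Moreover, $T_{l;s}\simeq T_{j;t}$ if and only if $x_{l;s}=x_{j;t}$ in the cluster algebra with principal coefficients at $t_0$.
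\end{thm}

\begin{proof}
At $t=s$, the index is $(a_l)$ and the $F$-polynomial is $1$. Suppose the first statement holds at $t$, with values $g$ and $F$, and let $t'$ be a neighbour. Lemma \ref{index} and propositions \ref{Fmutation} and \ref{FZ} give
\[
F_X^{t'}(y')=(y_k')^{h}(1+y_k')^{g_k}F(y),\qquad F'(y')=(y_k')^{-h_k}(1+y_k')^{g_k}F(y).
\]
Both are polynomials in $y'$ which are not divisible by $y_k'$. Hence $h=-h_k$ and $F_X^{t'}=F'$. Lemma \ref{index} then gives $\ind_{t'}X=g'$.

For the second statement, take $X=T_{l;s}$. The separation formula \cite[corollary 6.3]{FZ07} expresses $x_{l;s}$ as the product of $x_t^{\ind_tX}F_X^t(\hat y_t)$ and a Laurent monomial in the frozen variables, which is $1$ if $F_X^t=1$. So $X\simeq T_{j;t}$ implies $x_{l;s}=x_{j;t}$.

Conversely, suppose that $x_{l;s}=x_{j;t}$. The extended exchange matrix has full rank, so the $\hat y_{i;t}$ are algebraically independent Laurent monomials. Thus $F_X^t$ has a single term, and $M(T_t)=0$. By lemma \ref{index}, $h=0$ for every $k$. Therefore $T^1=0$ and $X\in\add T_t$. Its index shows that $X\simeq T_{j;t}$.
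\end{proof}

\section{Applications}

\subsection{A tower of division algebras}
Fix positive integers $d_1,\dots,d_n$. Consider the pairs $(p,a)$ with $p$ prime and $1\leq a\leq\max_iv_p(d_i)$. Let $K=K_\nu$ have one variable $z_{p,a}$ for each pair, and let $\zeta_p$ be a primitive $p$-th root of unity. Let $\Omega$ be the generalized Clifford algebra over $K$ with generators $\xi_{p,a}$ and relations
\[
\xi_{p,a}^p=z_{p,a},\qquad\xi_{p,a}\xi_{p,a+1}=\zeta_p\,\xi_{p,a+1}\xi_{p,a},
\]
all other pairs of generators commuting. The ordered monomials in which each $\xi_{p,a}$ has exponent less than $p$ form a basis.

Endow $K$ with its lexicographic valuation $v$, with values in $\Z^\nu$, and give $\xi_{p,a}$ the value $v(z_{p,a})/p$. The basis monomials have distinct values modulo $\Z^\nu$. So every non-zero element has a single leading term, and leading terms multiply. Hence $\Omega$ has no zero divisors and is a division algebra.

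For $d$ dividing $\lcm(d_1,\dots,d_n)$, let $\Omega(d)$ be the subalgebra generated by the $\xi_{p,a}$ with $a\leq v_p(d)$. It is a division algebra of dimension $d$. Put $D_i=\Omega(d_i)$ and
\[
\Pp_i=\{(p,e)\mid e=v_p(d_i)\text{ is odd}\},\qquad\Theta_{ij}=\prod_{(p,e)\in\Pp_i\cap\Pp_j}\Z/p\Z.
\]

\begin{lem}\label{tower}
One can identify $I_i$ with $\prod_{(p,e)\in\Pp_i}\Z/p\Z$ so that the $G$-orbits in $I_i\times I_j$ are the fibres of the map $(u,v)\mapsto u-v\in\Theta_{ij}$. All simple $(D_j,D_i)$-bimodules have dimension $\lcm(d_i,d_j)$. Their split matrices are $\kappa_{ij}$ times the indicator functions of the orbits, for a single positive integer $\kappa_{ij}=\kappa_{ji}$.
\end{lem}

\begin{proof}
The centre of $\Omega(d)$ is spanned by monomials. Let $e=v_p(d)$, and put $n_0=n_{e+1}=0$. The monomial $\prod_{a=1}^e\xi_{p,a}^{n_a}$ is central if and only if $n_{a-1}\equiv n_{a+1}$ modulo $p$ for $1\leq a\leq e$. So the centre of $D_i$ is generated by the elements
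\[
\omega_{p,e}=\xi_{p,1}\xi_{p,3}\cdots\xi_{p,e},\qquad(p,e)\in\Pp_i.
\]
For fixed $p$, the elements $\omega_{p,e}^p=z_{p,1}z_{p,3}\cdots z_{p,e}$ are independent modulo $p$-th powers in $K^\times$. Choose a $p$-th root of each in $E$. This gives the description of $I_i$. By Kummer theory, $G$ acts by translations, through a surjection onto the product of the $\Z/p\Z$ indexed by $\bigcup_i\Pp_i$. The description of the orbits follows.

Let $\ell=\lcm(d_i,d_j)$. Every bimodule has dimension divisible by $\ell$, so $\Omega(\ell)$ is a simple bimodule. Twist its right action by the automorphisms of $D_i$ which multiply the $\xi_{p,e}$, for $(p,e)\in\Pp_i\cap\Pp_j$, by powers of $\zeta_p$. These automorphisms translate $I_i$, so we obtain a simple bimodule of dimension $\ell$ for every orbit. As the orbits have equal size, the multiplicity $\kappa_{ij}$ is the same for all of them, and it is symmetric in $i$ and $j$.
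\end{proof}

\begin{thm}\label{main}
If $B$ has a skew-symmetrizer satisfying $(*)$, then it is the exchange matrix of a stable species over some $K_\nu$. In particular, it has a strict model over $K_\nu$.
\end{thm}

\begin{proof}
Take the above algebras $D_i$ for this skew-symmetrizer. If $p\nmid b_{ij}b_{ji}$, then $v_p(d_i)=v_p(d_j)$. Hence the set
\[
\Pp_{ij}^0=\{(p,e)\in\Pp_i\mid p\nmid b_{ij}b_{ji}\}
\]
is symmetric in $i,j$ and contained in $\Pp_i\cap\Pp_j$. Let $\Theta_{ij}^0$ be the corresponding quotient of $\Theta_{ij}$. These sets and groups remain fixed during the proof. Condition $(*)$ says that $\Pp_{ik}^0\cap\Pp_{kj}^0=\emptyset$ for distinct $i,j,k$.

Suppose $b_{ij}>0$. As $d_ib_{ij}=-d_jb_{ji}$, the number $n_{ij}=d_ib_{ij}/\lcm(d_i,d_j)$ is an integer. For $(p,e)\in\Pp_i\cap\Pp_j$, we have $v_p(n_{ij})=v_p(b_{ij})=v_p(b_{ji})$. So $q=|\Theta_{ij}|/|\Theta_{ij}^0|$ divides $n_{ij}$. Choose a function $f_{ij}:\Theta_{ij}^0\to\mathbb N$ with sum $n_{ij}/q$ whose values differ by at most $1$. Let $A_{ij}$ contain the simple bimodule indexed by $\theta\in\Theta_{ij}$ with multiplicity $f_{ij}(\theta)$. It has $n_{ij}$ simple summands, hence dimension $d_ib_{ij}$. We obtain a species with exchange matrix $B$, whose split matrix has the following property:
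\begin{itemize}
\item[(P)] the diagonal blocks vanish, and for $i\neq j$ the entries of $\tB_{ij}$ are $\kappa_{ij}f_{ij}(u-v)$, where $f_{ij}:\Theta_{ij}^0\to\Z$ has values differing by at most $1$.
\end{itemize}
Such a function cannot take both a positive and a negative value, so (P) implies coherence. It remains to show that $\tilde\mu_k$ preserves (P).

Changes of sign preserve it. The diagonal blocks stay zero, since $\tB_{ik}$ and $\tB_{ki}$ have opposite signs. Let $i,j,k$ be distinct. The $(u,v)$ entry of $\tB_{ik}\tB_{kj}$ is
\[
\kappa_{ik}\kappa_{kj}\sum_{w\in I_k}f_{ik}(u-w)f_{kj}(w-v).
\]
By $(*)$, the two factors depend on disjoint sets of coordinates of $w$. So the sum is $|I_k|$ times the product of the means of $f_{ik}$ and $f_{kj}$, and it does not depend on $(u,v)$. By (P) and lemma \ref{tower}, both blocks are, up to sign, split matrices of bimodules. Their product is therefore, up to sign, the split matrix of a tensor product, and its entries are divisible by $\kappa_{ij}$. Thus $\tilde\mu_k$ adds an integer constant to $f_{ij}$, and (P) is preserved.

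The species is therefore stable, and theorem \ref{existence} applies.
\end{proof}

\begin{cor}\label{cases}
The matrix $B$ has a strict model over some $K_\nu$ in each of the following cases:
\begin{enumerate}
\item $n\leq5$;
\item $B$ has a skew-symmetrizer whose entries are squares.
\end{enumerate}
\end{cor}

\begin{proof}
In case (2), condition $(*)$ is empty. In case (1), let $p$ be a prime dividing some $d_i$, and sort the indices by the parity of $v_p(d_i)$. One of the two classes has at most two elements. After multiplying all $d_i$ by $p$ if necessary, it is the odd class. If $i$ is in this class and $p\nmid b_{ij}b_{ji}$, then $j\neq i$ is in the same class. So $(*)$ holds for $p$, and the other primes are not affected.
\end{proof}

\begin{rem}
Condition $(*)$ also holds when the $d_i$ are pairwise coprime, and when $d_j$ divides $b_{ij}$ for all $i,j$. In both cases, $p\mid d_i$ implies $p\mid b_{ji}$ for all $j$. This recovers the matrices of \cite{LZ16} and those of \cite{De10} mentioned in the introduction.
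\end{rem}

\subsection{Matrices without a model}\label{nogo}
As in the counterexample of \cite{De10}, we force one bimodule to be cancelled in several ways. We first show that such cancellations make sense in an arbitrary model.

Fix a model, a vertex $t$, and indices $i,j$ with $b_{ij}>0$, where $b=b^t$. Let $k$ satisfy $b_{jk}>0$ and $b_{ki}>0$, and let $t_k$ be the neighbour of $t$ in direction $k$. Put
\[
P_k=A^{t_k}_{kj}\tens_{H_k^{t_k}}A^{t_k}_{ik}.
\]
By lemma \ref{basic}, this is an $(H_j^t,H_i^t)$-bimodule. It is free of rank $b_{ik}b_{kj}$ on the right and of rank $b_{jk}b_{ki}$ on the left.

\begin{lem}\label{composition}
Composition induces a bimodule map $c_k:P_k\to A_{ij}^t$. Let $\mathcal S$ be a set of such indices $k$, with $b_{kk'}=0$ for $k,k'\in\mathcal S$ and $\sum_{k\in\mathcal S}b_{ik}b_{kj}=b_{ij}$. Then the $c_k$ induce an isomorphism $\bigoplus_{k\in\mathcal S}P_k\simeq A_{ij}^t$.
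\end{lem}

\begin{proof}
Consider a composite $T_i\to T_k^*\to T_j$ whose first map factors through $\add T_l$ with $l\neq i,k$. If $l\neq j$, it vanishes in $A_{ij}^t$. If $l=j$, it is a sum of maps ending with an endomorphism of $T_j$ which factors through $T_k^*$. Such an endomorphism vanishes in $H_j^t=H_j^{t_k}$. The same argument applies to the second map, so $c_k$ is well defined.

Mutate $t$ once at each element of $\mathcal S$, and let $t''$ be the vertex reached. The row and column of $k\in\mathcal S$ are unchanged by the other mutations. So $T_{k;t''}$ and $T_{k;t_k}$ are both cones of a minimal left $\add(\bigoplus_{l\notin\mathcal S}T_l)$-approximation of $T_k$, and they are isomorphic. Moreover
\[
b_{ij}^{t''}=b_{ij}-\sum_{k\in\mathcal S}b_{ik}b_{kj}=0,
\]
so $A_{ij}^{t''}=0$ by lemma \ref{basic}. Thus every map $T_i\to T_j$ is a sum of maps factoring through the $T_{k;t_k}$ with $k\in\mathcal S$, or through the $T_l$ with $l\notin\mathcal S\cup\{i,j\}$. This says that $\bigoplus P_k\to A_{ij}^t$ is surjective. Both sides are free of rank $b_{ij}$ over the semilocal ring $H_i^t$, so it is bijective.
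\end{proof}

The next lemma explains the appearance of squares.

\begin{lem}\label{square}
Let $R$ and $S$ be non-zero semilocal rings. Let $M$ be an $(R,S)$-bimodule, free of rank $r$ on the left and of rank $s$ on the right. Let $N$ and $N'$ be $(S,R)$-bimodules, free of finite rank on each side. Suppose that there are bimodule isomorphisms
\[
M\tens_SN\simeq R^w,\qquad N'\tens_RM\simeq S^w
\]
for some $w\geq1$. Then $rs$ is a square. Moreover, the semisimple quotients of $R$ and $S$ have the same number of simple factors, and if they are commutative then $r=s$.
\end{lem}

\begin{proof}
We have $N^w\simeq N'\tens M\tens N\simeq N'^w$. Replacing $N$ and $N'$ by this bimodule and $w$ by $w^2$, we may assume $N=N'$.

Let $X$ be a left $S$-module, or an $(S,R)$-bimodule, such that $M\tens X$ is semisimple. Then $X$ is semisimple. Indeed, an inclusion $Y\subset X$ splits after applying $M\tens-$. Applying $N\tens-$ shows that $Y^w\subset X^w$ splits, hence so does $Y\subset X$. The same holds for $N\tens-$, $-\tens M$ and $-\tens N$.

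\emph{Reduction to semisimple rings.} Let $J_R$ and $J_S$ be the radicals. As $N\tens(M/MJ_S)\simeq(S/J_S)^w$, the left $R$-module $M/MJ_S$ is semisimple. So $J_RM\subset MJ_S$. By symmetry, $J_RM=MJ_S$ and $J_SN=NJ_R$. All hypotheses therefore pass to the quotients by the radicals, and we may assume that $R$ and $S$ are semisimple.

\emph{Reduction to simple rings.} Let $e,e'$ be primitive central idempotents of $R$, and $f$ one of $S$. If $eMf$ and $fNe'$ are non-zero, then so is $e(M\tens N)e'$, and $e=e'$. Since $N\tens M\simeq S^w$, both $Mf$ and $fN$ are non-zero. So there is a unique $e$ with $eMf\neq0$, and it is the unique one with $fNe\neq0$. By symmetry, this defines a bijection between the simple factors of $R$ and those of $S$, and $eM=Mf$, $fN=Ne$. Passing to one pair of factors, we may assume that $R$ and $S$ are simple artinian.

\emph{The simple case.} Now $R$ and $S$ are simple bimodules over themselves, so $M$ and $N$ are semisimple bimodules. Write $M^\vee=\Hom_S(M,S)$. Let $M_0$ be a simple summand of $M$. Then $M_0^\vee$ is simple, by duality over $S$. As $N\tens M_0$ is a non-zero summand of $S^w$, it has a non-zero bimodule map to $S$. By adjunction, $M_0^\vee$ is a quotient of $N$, hence a summand. It follows that $\End_S(M)\simeq M\tens_SM^\vee$ is a direct sum of copies of the bimodule $R$. As a left module it is $M^s\simeq R^{rs}$, so there are $rs$ copies.

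Let $C$ be the ring of bimodule endomorphisms of $M$, which is the centralizer of $R$ in $\End_S(M)$. By the previous paragraph, $C$ has dimension $rs$ over the field $Z(R)$, and
\[
\End_S(M)=R\tens_{Z(R)}C.
\]
The left-hand side is a simple ring with centre $Z(S)$. So $C$ is simple, and its centre is $Z(S)$, acting on $M$ from the right. Exchanging the two sides, its centre is also $Z(R)$, acting from the left. Thus $C$ is central simple of dimension $rs$ over $Z(R)$, and $rs$ is a square. If $R$ and $S$ are commutative, they act on $M$ as the same field, so $r=s$.
\end{proof}

\begin{df}
Let $r,s\geq1$ and $w=rs$. The matrix $B(r,s)$ has indices
\[
1,\ 2,\ 3,\ 4,\qquad a_0,\dots,a_w,\qquad c_0,\dots,c_w.
\]
Its non-zero entries are
\[
(b_{12},b_{21})=(r,-s),\qquad(b_{23},b_{32})=(s,-r),\qquad(b_{34},b_{43})=(r,-s),
\]
and, for $0\leq l\leq w$,
\[
b_{3a_l}=b_{a_l1}=b_{4c_l}=b_{c_l2}=1,\qquad b_{a_l3}=b_{1a_l}=b_{c_l4}=b_{2c_l}=-1.
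\]
It is skew-symmetrized by $d_1=d_3=d_{a_l}=s$ and $d_2=d_4=d_{c_l}=r$.
\end{df}

\begin{thm}\label{obstruction}
The matrix $B(r,s)$ has a model if and only if $rs$ is a square. If $r\neq s$, it has no model as in example \ref{group}, and no model in which the $H_i^t$ are commutative modulo their radicals.
\end{thm}

\begin{proof}
If $rs$ is a square, then $r/\gcd(r,s)$ and $s/\gcd(r,s)$ are squares, and corollary \ref{cases} gives a model.

Conversely, take a model, and write $H_i=H_i^{t_0}$ and $A_{ij}=A_{ij}^{t_0}$. Let $t$ be the neighbour of $t_0$ in direction $2$. Then $b_{13}^t=w$, and the rows and columns of the $a_l$ are unchanged. Apply lemma \ref{composition} at $t$ with $(i,j)=(1,3)$. The set $\mathcal S=\{2\}$ gives
\[
A_{23}\tens_{H_2}A_{12}\simeq A_{13}^t.
\]
We may also take for $\mathcal S$ any $w$ of the $w+1$ indices $a_l$. So the images of any $w$ of the bimodules $P_{a_l}$ form a direct sum decomposition of $A_{13}^t$. For $l\neq l'$, both $P_{a_l}$ and $P_{a_{l'}}$ are then complements of the sum of the $w-1$ others, so they are isomorphic. Hence
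\[
A_{23}\tens_{H_2}A_{12}\simeq P^w,
\]
where the $(H_3,H_1)$-bimodule $P$ is free of rank one on each side.

Such a bimodule is invertible. Indeed, identify $P$ with $H_3$ as a left module. The right action is given by an injective ring morphism $\varphi:H_1\to H_3$, and $H_3=x\varphi(H_1)$ for some $x$. Then $x$ has a right inverse, so it is a unit of the semilocal ring $H_3$, and $\varphi$ is bijective.

Put $M=A_{23}$ and $N=A_{12}\tens_{H_1}P^{-1}$. We have shown that $M\tens_{H_2}N\simeq H_3^w$. Now repeat the argument at the neighbour of $t_0$ in direction $3$, with $(i,j)=(2,4)$ and the indices $c_l$. It gives $A_{34}\tens_{H_3}M\simeq P'^w$ with $P'$ invertible. So $N'=P'^{-1}\tens_{H_4}A_{34}$ satisfies $N'\tens_{H_3}M\simeq H_2^w$. By lemma \ref{basic}, $M$ is free of rank $r$ on the left and of rank $s$ on the right. Lemma \ref{square} shows that $rs$ is a square.

The same lemma gives $r=s$ in the commutative case. In the situation of example \ref{group}, it gives $o_2=o_3$. Then $b_{23}=-b_{32}$, that is, $r=s$.
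\end{proof}

\begin{rem}
By theorem \ref{existence}, $B(1,2)$ is not the exchange matrix of any stable species over an uncountable field of characteristic $0$, and $B(1,4)$ is not that of a stable species of fields. More generally, \cite[question 2.23]{GL17} has a negative answer for every theory of species with potential whose non-degenerate mutations are realized by exchange triangles as in definition \ref{model}.
\end{rem}

\begin{cor}\label{dichotomy}
The three conditions of theorem D are equivalent.
\end{cor}

\begin{proof}
Clearly (2) implies (1). If (1) holds and $r,s\in S$, then $B(r,s)$ has a model, so $rs$ is a square by theorem \ref{obstruction}. If (3) holds, the elements of $S$ have the same squarefree part. Dividing by it turns any skew-symmetrizer with entries in $S$ into one made of squares, and corollary \ref{cases} gives (2).
\end{proof}

\end{document}
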